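\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Qp{\Q_p}
\def\Qpbar{\overline{\Q}_p}
\def\G{\mathbf{G}}
\def\LB{{\mathbb L}}
\def\cc{\mathfrak{c}}
\def\dom{{\rm dom}}
\def\ind{{\rm ind}}
\def\Gr{{\rm Gr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definit}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Derived completions and de Rham parameters]{Derived unitary completions and de Rham parameters for $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be an irreducible smooth representation and $\rho$ an irreducible algebraic representation of an arbitrary connected reductive group over a $p$-adic field. We prove that the derived unitary completion of $\pi\otimes\rho$ is non-zero if and only if the Fargues--Scholze parameter of $\pi$ comes from a de Rham parameter with the Hodge--Tate weights attached to $\rho$. The term of degree zero is non-zero exactly when $\pi\otimes\rho$ has an invariant norm. Thus a norm always implies the existence of a de Rham parameter, as Breuil and Schneider showed for unramified representations of split groups, and the converse always holds up to a homological shift.
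\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notations}

Let $L$ be a finite extension of $\Qp$. Breuil and Schneider conjectured that a Weil--Deligne representation and a regular set of Hodge--Tate weights belong to a de Rham representation exactly when a certain locally algebraic representation $\pi\otimes\rho$ of ${\rm GL}_n(L)$ has an invariant norm (\cite[Conj.4.3]{BS}). They proved that a norm forces the existence of the Galois representation when $\pi$ is unramified. Extending \cite{ST}, they did the same for unramified representations of split groups (\cite[Cor.3.3, Th.6.3, Th.7.2]{BS}). The converse in that setting is \cite[Conj.6.1]{BS}.

For ${\rm GL}_n$, the passage from norms to Galois representations was then established in general by Hu \cite{Hu}. He showed that an admissible filtration exists if and only if the Jacquet modules of $\pi$ satisfy the inequalities which Emerton \cite{Em} had found to be necessary for a norm. Norms themselves have been constructed, among other cases, for ${\rm GL}_2(\Qp)$ (\cite{BB}), for discrete series (\cite{So}), for some unramified principal series (\cite{GK}), and by patching under automorphy hypotheses (\cite{CEG}, \cite{Py}).

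Here we treat every connected reductive group, every irreducible $\pi$ and every $\rho$, with no condition on $p$. On the Galois side we use the semisimple parameter of Fargues and Scholze \cite{FS}. On the other side we consider all the derived functors of the universal unitary completion. Theorem \ref{main} states that one of them is non-zero on $\pi\otimes\rho$ if and only if Emerton's inequalities hold, if and only if there is a de Rham parameter with the prescribed invariants. In particular an invariant norm implies the existence of such a parameter.

The theorem is stated in section 2. In section 3, we prove non-vanishing by cutting the building into cones and taking, on each cone, the cohomology of a different unipotent group. The use of estimates on Jacquet modules to contract a completed chain complex of the building is modelled on the theory of tempered representations (\cite{Me}, \cite{OS}). In section 4, we bound the slopes of Frobenius on spaces of local shtukas, starting from results of Mieda \cite{Mi} and Lu--Zheng \cite{LZ} on rigid spaces. Related questions are studied in \cite{Kos} and, over function fields, in \cite{Laf}. Section 5 deduces that a representation whose parameter violates Mazur's inequality is parabolically induced and has zero derived completion. In section 6, we construct the Galois parameters by the method of generic filtrations of \cite{FR} and \cite[\S6]{ST}.

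We do not determine the degrees in which the derived completion is non-zero. The conjectures of \cite{BS} predict that degree zero occurs for the representations considered there, and this is not proved here. For a general irreducible $\pi$ it is false (Remark \ref{shift}).

We write $q$ for the cardinality of the residue field of $L$, $\varpi$ for a uniformizer, and $v$ for the valuation of $\Qpbar$ with $v(q)=1$. We fix $q^{1/2}\in\Qpbar$. Arithmetic Frobenius elements of the Weil group $W_L$ have degree $1$ and correspond to inverses of uniformizers. The cyclotomic character has Hodge--Tate weight $1$. Let $\G$ be a connected reductive group over $L$ and $G:=\G(L)$. Its based root datum over $\overline L$ has lattices $X^*$ and $X_*$, with their Galois action, and Weyl group $W$. We write $\eta$ for the half sum of the positive roots, $\le$ for the dominance order and $x^\dom$ for the dominant conjugate of $x$. An $L$-rational cocharacter $\lambda$ defines a parabolic subgroup $P_\lambda=M_\lambda N_\lambda$ of $G$, with $\lambda$ positive on $N_\lambda$. The functors $i_P$ and $r_P$ are normalized, and $\omega_\tau$ is the central character of $\tau$. Smooth representations have coefficients in $\Qpbar$. Finitely generated ones have models over a finite extension $K$ of $\Qp$. Banach spaces are formed over such a $K$, which we enlarge when needed.

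\section{Derived completions and the main theorem}

We introduce the four conditions to be compared.

Fix an irreducible rational representation $\rho$ of ${\rm Res}_{L/\Qp}\G$ over $\Qpbar$. Extend each embedding $\sigma:L\hookrightarrow\Qpbar$ to $\overline L$. The highest weight of $\rho$ is then a family $(\xi_\sigma)_\sigma$ in $X^*$. With a bar denoting the Galois average, we put:
$$y:=\eta+\frac1{[L:\Qp]}\sum_\sigma\overline{\xi}_\sigma .$$
If $\lambda$ is an $L$-rational cocharacter, then $t=\lambda(\varpi)$ acts on $\rho^{N_\lambda}$ by a scalar $\xi(t)$ of valuation $\langle\lambda^\dom,y-\eta\rangle$. It is an eigenvalue of $\rho(t)$ of smallest absolute value.

For a finitely generated smooth representation $D$, let $B(D)$ be the separated completion of $D\otimes\rho$ with respect to a finitely generated $\mathcal O_K[G]$-submodule spanning it. This is an additive functor to Banach spaces, and $B(\ind_U^G1)$ is the space $B_U^G(\rho_U)$ of \cite[\S2]{BS}. By Bernstein \cite{Be}, a finitely generated smooth $\pi$ has a finite resolution $D_\bullet$ by finitely generated projective smooth representations. We define:
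$$\LB_i(\pi):=H_i(B(D_\bullet)),$$
where no closures are taken. This is independent of $D_\bullet$, and defines a homological functor on the bounded derived category of finitely generated smooth representations.

\begin{lem}\label{zero}
We have $\LB_0(\pi)\ne0$ if and only if $\pi\otimes\rho$ has a non-zero invariant seminorm.
\end{lem}
\begin{proof}
Such a seminorm extends to $B(D_0)$ and vanishes on the image of $B(D_1)$. Suppose there is none, and let $\Lambda_0\subset D_0\otimes\rho$ be a finitely generated spanning $\mathcal O_K[G]$-submodule. Then $p\Lambda_0$ maps onto $\pi\otimes\rho$. By finite generation, $\Lambda_0\subseteq p\Lambda_0+\partial\Lambda_1$ for some finitely generated $\Lambda_1\subset D_1\otimes\rho$. Successive approximation shows that $B(D_1)\to B(D_0)$ is onto.
\end{proof}

If $\pi$ is irreducible, so is $\pi\otimes\rho$ (\cite{Pr}), and the seminorm is a norm.

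\begin{definit}
A representation $\pi$ of finite length satisfies {\it Emerton's condition} if, for every $L$-rational cocharacter $\lambda$ and every irreducible subquotient $\tau$ of $r_{P_\lambda}\pi$, one has:
\begin{equation}\label{emerton}
v\big(\omega_\tau(\lambda(\varpi))\big)+\langle\lambda^\dom,y\rangle\ge0.
\end{equation}
\end{definit}

Let $t=\lambda(\varpi)$ and let $N_0\subset N_\lambda$ be a compact open subgroup with $tN_0t^{-1}\subseteq N_0$. The operator $U_t:=\sum_{n\in N_0/tN_0t^{-1}}nt$ is locally finite on $\pi^{N_0}$. The surjection $\pi^{N_0}\to r_{P_\lambda}\pi$ turns it into $q^{\langle\lambda^\dom,\eta\rangle}t$, and it is locally nilpotent on the kernel (\cite[\S4]{Ca}). So (\ref{emerton}) says that the eigenvalues of $\xi(t)U_t$ are integral.

Fix a prime $\ell\ne p$ and any field isomorphism $\overline\Q_\ell\simeq\Qpbar$. To an irreducible $\pi$, \cite{FS} attaches a semisimple parameter $\varphi_\pi:W_L\to{}^LG(\Qpbar)$. Here ${}^LG=\widehat G\rtimes{\rm Gal}(L'/L)$ for a finite Galois extension $L'$ splitting $\G$, and we normalize $\varphi_\pi$ to agree with our reciprocity map for tori. Take $\gamma\in W_{L'}\subseteq W_L$ of degree $m\neq0$ and conjugate $\varphi_\pi(\gamma)$ into the dual torus. Its valuation divided by $m$ has a dominant conjugate:
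$$s_\pi\in X^*\otimes\Q,$$
which is Galois invariant and independent of $\gamma$. The parameter is compatible with normalized parabolic induction and with central characters (\cite[Th.I.9.6]{FS}). In particular, for an irreducible representation $\tau$ of any reductive group and a central $L$-rational cocharacter $\lambda$:
\begin{equation}\label{central}
v\big(\omega_\tau(\lambda(\varpi))\big)=-\langle\lambda,s_\tau\rangle .
\end{equation}

As $\eta$ need not be integral, we use the $C$-group of \cite{BG} in place of the double cover of \cite[\S7]{BS}:
$${}^CG:=({}^LG\times\mathbb G_m)/\langle((2\eta)(-1),-1)\rangle .$$
We put $\varphi^C_\pi(w):=(\varphi_\pi(w),q^{\deg(w)/2})$. The $\mu_\sigma:=(\xi_\sigma+\eta,\frac12)$ are cocharacters of ${}^CG$.

\begin{thm}\label{main}
Let $\pi$ be an irreducible smooth representation of $G$, or more generally a non-zero one of finite length whose irreducible subquotients all have the same parameter $\varphi_\pi$. The following are equivalent:
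\begin{enumerate}
\item[(i)] $\LB_i(\pi)\ne0$ for some $i\ge0$;
\item[(ii)] $\pi$ satisfies Emerton's condition;
\item[(iii)] $s_\pi\le y$;
\item[(iv)] there is a de Rham homomorphism ${\rm Gal}(\overline L/L)\to{}^CG(\Qpbar)$ over ${\rm Gal}(L'/L)$, with Hodge--Tate cocharacters $(\mu_\sigma)_\sigma$, whose Weil--Deligne parameter has semisimplification $\varphi_\pi^C$.
\end{enumerate}
The homomorphism in {\rm (iv)} can then be chosen potentially crystalline.
\end{thm}

The implication (iii) $\Rightarrow$ (ii) is immediate. For $\tau$ as in (\ref{emerton}), $s_\tau$ is $W$-conjugate to $s_\pi$. Hence $\langle\lambda,s_\tau\rangle\le\langle\lambda^\dom,s_\pi\rangle\le\langle\lambda^\dom,y\rangle$, and one applies (\ref{central}). We prove (ii) $\Rightarrow$ (i) in \S3, (i) $\Rightarrow$ (iii) in \S5 and (iii) $\Leftrightarrow$ (iv) in \S6.

\begin{cor}
If $\pi\otimes\rho$ has an invariant norm, then {\rm (iv)} holds. The converse is true if $\pi$ is essentially square integrable.
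\end{cor}
\begin{proof}
The first assertion follows from Lemma \ref{zero}. Condition (ii) for central $\lambda$ says that $\pi\otimes\rho$ has a unitary central character. For essentially square integrable $\pi$, this gives a norm by the main theorem of \cite{So}.
\end{proof}

\begin{rem}
For the representation $\pi$ of \cite[Conj.4.3]{BS}, the theorem and \cite[Th.1.2]{Hu} show that (i) is equivalent to condition (ii) of that conjecture, with its prescribed monodromy. For split $\G$ and $\pi=H_{1,\zeta}$ as in \cite[\S6]{BS}, condition (iii) reads $\zeta\in\mathbf T'_{\xi,\rm norm}$, and the maximal separated quotient of $\LB_0(\pi)$ is the space $B_{\xi,\zeta}$ of \cite[Conj.6.1]{BS}.
\end{rem}

\begin{rem}\label{shift}
Let $G={\rm SL}_2(L)$, $\pi=1$ and $\rho\ne1$. Then (ii) holds but there is no invariant norm. So positive degrees cannot be omitted in (i).
\end{rem}

\section{Non-vanishing}

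In this section $\pi$ is any non-zero representation of finite length satisfying Emerton's condition.

Let $X$ be the extended building of $G$ and $A$ the apartment of a maximal split torus $\mathbf S$. Choose a rational point of $A$ lying on no wall, and let $I$ be its Iwahori subgroup. We identify $A$ with $X_*(\mathbf S)\otimes\R$ so that this point is $0$ and $\lambda(\varpi)$ acts as the translation by $\lambda$. Let $\Psi$ consist of the roots of $\mathbf S$ and of the $\pm\chi$, where $\chi$ runs over a basis of the $L$-rational characters of $\G$. For sufficiently divisible $m$, the hyperplanes $\beta=a$, with $\beta\in\Psi$ and $a\in\frac1m\Z$, include the walls and are permuted by the normalizer of $\mathbf S$. They define a $G$-invariant cell structure on $X$. Let $C_\bullet$ be its chain complex.

The hyperplanes $\beta=0$ cut $A$ into relatively open simplicial cones $\cc$, each a union of cells. Put $N_\cc:=N_\lambda$ for $\lambda\in\cc$, and $I_\cc:=I\cap N_\cc$. We recall two facts from Bruhat--Tits theory (\cite[\S\S2-3]{Ti}). First, $A$ is a strict fundamental domain for $I$, and $Ix=I_\cc x$ for $x\in\cc$ by the Iwahori decomposition. Second, the stabilizer $N_F$ in $N_\cc$ of a cell $F\subset A$ is generated by root group elements. Each of them fixes a half-apartment $\{\beta\le a\}\supset F$ with $\beta$ positive on $\cc$. In particular $N_F\subseteq I_\cc$ if $F\subset\cc$.

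A {\it level} is a family of finite dimensional subspaces $\pi_F\subset\pi$, indexed by the cells of $X$, with $\pi_{gF}=g\pi_F$. It defines a finitely generated subrepresentation of $C_k\otimes\pi$, whose image under $B$ is the completed direct sum:
$$\widehat{\bigoplus}_{\dim F=k}\ \pi_F\otimes\rho$$
for any $G$-equivariant family of norms. Let $\widehat C_k$ be the union of these Banach spaces over all levels. We obtain a complex $\widehat C_\bullet$. Continuous cochains with values in $\widehat C_k$ are understood to have values in one level, and $\widehat C_k$ is placed in cohomological degree $-k$. We have $\widehat C_k=\bigoplus_\cc\widehat C_k(\cc)$, where $\widehat C_k(\cc)$ is supported on the cells in $I\cc$. Discarding faces outside $I\cc$ makes $\widehat C_\bullet(\cc)$ a complex.

\begin{lem}\label{cone}
Let $E$ be a finite dimensional smooth representation of $I_\cc$. Then the continuous hypercohomology $H^n(I_\cc,\widehat C_\bullet(\cc)\otimes E)$ is zero for $n<0$.
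\end{lem}
\begin{proof}
Let $\omega_1,\dots,\omega_d\in X_*(\mathbf S)$ generate the rays of $\cc$, and put $t_i:=\omega_i(\varpi)$. The cells in $\cc$ have dimension at most $d$. By the hypercohomology spectral sequence, it suffices to show that the complex:
$$R^j_\bullet:=H^j(I_\cc,\widehat C_\bullet(\cc)\otimes E)$$
is exact for $j<d$.

{\it Step 1: Description of $R^j_\bullet$.} Let $\mathfrak n$ be the Lie algebra of $N_\cc$ over $\Qp$ and $H^j:=H^j(\mathfrak n,\rho)$. For $N'\subset N_\cc$ compact open and $D$ a finite dimensional smooth representation of $N'$, Lazard's theorem (\cite[V.2.4]{Laz}) gives:
$$H^j(N',D\otimes\rho)=D^{N'}\otimes H^j,$$
compatibly with restriction and conjugation. By Shapiro's lemma, the orbit of a cell $F\subset\cc$ thus has cohomology $(\pi_F\otimes E)^{N_F}\otimes H^j$ at a given level.

Write $F=t_FF_0$, where $t_F$ is a product of non-negative powers of the $t_i$ and $F_0$ belongs to a fixed finite set of cells in $\cc$. After conjugation by $t_F^{-1}$, the integral cohomology of the orbit is that of $N_{F_0}$ with values in a lattice $\pi_{F_0}^\circ\otimes\rho^\circ\otimes E^\circ$ depending only on $F_0$. Here $u$ acts on $E^\circ$ through $t_Fut_F^{-1}$. Some open normal subgroup $N'$ of $N_{F_0}$, independent of $t_F$, acts trivially on $\pi_{F_0}$ and on $E$. The $\mathcal O_K$-modules $H^j(N',\rho^\circ)$ are finitely generated. Restriction to $N'$ and corestriction now show that the torsion of the integral cohomology is bounded independently of $F$. They also show that the norm it defines on $(\pi_F\otimes E)^{N_F}\otimes H^j$ is uniformly equivalent to:
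\begin{equation}\label{norm}
x\longmapsto\|(t_F^{-1}\otimes1_E\otimes t_F^{-1})x\|,
\end{equation}
for a fixed norm $\|\ \|$ on $\pi_{F_0}\otimes E\otimes H^j$.

Continuous cohomology is computed by a resolution of $\Z_p$ by finite free $\Z_p[[I_\cc]]$-modules. So the bound on torsion implies that it commutes with our completed direct sum. Hence $R^j_k$ is the union over all levels of the completed direct sums of the $(\pi_F\otimes E)^{N_F}\otimes H^j$ for the norms (\ref{norm}). Any map coming from a map on $C_\bullet$ acts as the identity on the factor $H^j$.

{\it Step 2: Choice of a direction.} Apply Kostant's theorem \cite{Ko} to ${\rm Res}_{L/\Qp}\G$ over $\Qpbar$. It decomposes $H^j$ into irreducible representations $H_w$ of the Levi subgroup, indexed by certain Weyl group elements $w$ of length $j$. The highest weight of $H_w$ is the dot translate by $w$ of that of $\rho$. The difference of the two is a combination of at most $j$ simple roots, and each simple root pairs non-trivially with at most one $\omega_i$. As $j<d$, some $\omega=\omega_i$ is orthogonal to this difference. Then $t:=t_i$ acts on $H_w$ by $\xi(t)$. By Step 1, $R^j_\bullet$ is a direct sum of complexes $R^w_\bullet$, and we treat each of them with its own $\omega$.

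{\it Step 3: The shift.} For a cell $F$ in the linear span of $\cc$, let $D(F)$ be the intersection of this span with all half-spaces $\{\beta\le a\}\supset F$, where $\beta\in\Psi$ is positive on $\cc$ and $a\in\frac1m\Z$. This convex subcomplex contains $F-\omega$, is fixed by $N_F$, and contains $D(F')$ for every face $F'$ of $F$. Let $\phi(F):=F-\omega$. By acyclic carriers there is a homotopy $h$, commuting with the translations by the $\omega_i$, such that $h(F)$ is supported in $D(F)$ and:
$$1-\phi=\partial h+h\partial .$$
If $F$ is disjoint from $\cc$, so is $D(F)$. We may therefore discard all cells outside $\cc$. Since $N_F$ fixes $D(F)$, the maps $\phi$ and $h$ extend $I_\cc$-equivariantly to the cells of $I_\cc\cc=I\cc$. Tensor them with the identity of $\pi\otimes\rho\otimes E$. By periodicity, they map each level boundedly into a larger one. So $1-\phi$ is homotopic to zero on $R^w_\bullet$.

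{\it Step 4: $1-\phi$ is bijective on $R^w_k$.} On the summand of $F$, the map $\phi^n$ is zero if $F-n\omega\not\subset\cc$. Otherwise it is the trace from $N_F$ to $N_{F-n\omega}$ on $\pi\otimes E$. The coset representatives can be taken in $N_\omega$. There is an integer $a$, independent of $F$ and $n$, such that they act trivially on $E$ whenever $F-(n+a)\omega\subset\cc$. In this case write $F-n\omega=t'F_0$, so that $F=t^nt'F_0$. In the coordinates (\ref{norm}), $\phi^n$ becomes:
$$(\xi(t)U_t)^n\otimes1_E\otimes1_{H_w},$$
where $U_t$ is formed with $N_{F_0}\cap N_\omega$.

The invariants of this group in $\pi_{F_0}$ lie in a finite dimensional $U_t$-stable space. On that space $\xi(t)U_t$ has integral eigenvalues, hence bounded powers. In general $\phi^n$ is, on the summand of $F$, either zero or a map of this kind followed by at most $a$ further applications of $\phi$. So all the $\phi^n$ map a given level into a single larger level, with a common bound. They eventually kill any finitely supported element. Hence $\sum_{n\ge0}\phi^n$ converges pointwise and inverts $1-\phi$. With Step 3, this shows that $R^w_\bullet$ is exact.
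\end{proof}

\begin{prop}
We have $\LB_i(\pi)\ne0$ for some $i$.
\end{prop}
\begin{proof}
Choose a finite dimensional smooth representation $E$ of $I$ and $0\ne z_0\in(\pi\otimes E)^I$. Put $E':=\rho^\vee\otimes E$ and $z:=z_0\otimes{\rm id}_\rho\in(\pi\otimes\rho\otimes E')^I$. Placed at the vertex $0$, it is a cocycle of degree zero in the total complex $\mathcal T$ of continuous cochains $C^\bullet(I,\widehat C_\bullet\otimes E')$.

The faces of a cell in $I\cc$ lie in sets $I\cc'$ with $\cc'$ in the closure of $\cc$, and then $I_{\cc'}\subseteq I_\cc$. Hence restricting the $\cc$-component of a cochain to $I_\cc$ defines a morphism of complexes:
$$\mathcal T\longrightarrow\mathcal T':=\bigoplus_\cc C^\bullet(I_\cc,\widehat C_\bullet(\cc)\otimes E').$$
The term $\cc=\{0\}$ is a subcomplex of $\mathcal T'$. Since $I_{\{0\}}=1$, its $H^0$ is $\pi\otimes\rho\otimes E'$. The quotient is filtered by the complexes attached to the other cones. As $\rho^\vee$ is a successive extension of trivial representations of $I_\cc$, Lemma \ref{cone} shows that this quotient has $H^{-1}=0$. So $\pi\otimes\rho\otimes E'$ injects into $H^0(\mathcal T')$, and the class of $z$ in $H^0(\mathcal T)$ is non-zero.

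Since $X$ is contractible, $C_\bullet\otimes\pi$ is a resolution of $\pi$, and there is a map of resolutions $D_\bullet\to C_\bullet\otimes\pi$. By finite generation it extends to $B(D_\bullet)\to\widehat C_\bullet$. Taking $I$-invariants is exact on smooth representations. So $z_0$ lifts to $(D_0\otimes E)^I$, and the image of the lift is homologous to $z_0$ in $(C_\bullet\otimes\pi\otimes E)^I$. The class of $z$ therefore comes from $H^0(I,B(D_\bullet)\otimes E')$. This group would vanish if $B(D_\bullet)$ were exact, because continuous cochains preserve exact sequences of Banach spaces.
\end{proof}

\section{Slopes of Frobenius on spaces of shtukas}

Our aim is to show that large slopes of $\varphi_\pi$ are visible in a Jacquet module of $\pi$.

Fix a dominant Galois invariant $\mu\in X_*$ and put $\mu^*:=(-\mu)^\dom$. Let $L_1/L'$ be a finite extension and $L_\infty$ the completion of $L_1(\mu_{p^\infty})$. The {\it slopes} of an $\ell$-adic representation of $W_{L_\infty}\subset W_L$ are the numbers $v(\alpha)/m$, where $\alpha$ is an eigenvalue of an element of degree $-m<0$. Let $\mathcal S_\mu$ be the Satake sheaf on the Schubert variety $\Gr_{\le\mu}$ of the $B_{\rm dR}^+$-Grassmannian, including its Tate twist by $\langle\mu,\eta\rangle$. Cohomology is taken after base change to an algebraically closed field.

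\begin{lem}\label{slopes}
Let $Y$ be a quasi-compact separated diamond, \'etale over $\Gr_{\le\mu,L_\infty}$. Then $H^*_c(Y,\mathcal S_\mu)$ is finite dimensional, with slopes in $[-\langle\mu,\eta\rangle,\langle\mu,\eta\rangle]$.
\end{lem}
\begin{proof}
Say that a diamond $Z$ over $L_\infty$ has property $(P_d)$ if, for every quasi-compact separated $Y$ \'etale over $Z$, the module $H^*_c(Y,\Z_\ell)$ is finitely generated and has slopes in $[0,d]$ after inverting $\ell$. By Mayer--Vietoris this can be checked on an open cover. It descends along $\Z_p$-torsors, since the cohomology of the base is a direct summand of that of the torsor.

The tilt of $L_\infty$ is the completed perfection of a local field $F$ of characteristic $p$. Let $S$ be a smooth rigid space of pure dimension $e$ over $F$. On both $H^*_c$ and $H^*$ of a smooth quasi-compact separated rigid space, the eigenvalues of geometric Frobenius elements are algebraic integers (\cite[\S7.1]{Mi}, \cite[\S1]{LZ}). By Poincar\'e duality, $S$ has $(P_e)$.

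Next let $Z_d\to\dots\to Z_1\to S$ be a tower of $(\mathbb P^1_{L_\infty})^\diamond$-bundles, each with a section. We claim that $Z_d$ has $(P_{d+e})$, by induction on $d$. The diamond of $S$ is perfectoid, so $Z_1$ is trivial locally on $S$. Cover $\mathbb P^1$ by copies of $\mathbb G_m$. Extracting all $p$-power roots of the coordinate and tilting gives a $\Z_p$-torsor over $(\mathbb G_{m,L_\infty})^\diamond\times S$. Its total space is the diamond of the smooth rigid space $\mathbb G_{m,F}\times_FS$. The rest of the tower pulls back to a tower of length $d-1$ over this space, and the claim follows.

Demazure varieties are such towers (\cite[\S19.3]{SW}, \cite[\S VI.5]{FS}). An Iwahori orbit $O$ of dimension $d$ in $\Gr_{\le\mu}$ is the complement, in a Demazure variety of dimension $d$, of divisors whose intersections are again Demazure varieties. Their pull-backs to $Y$ are quasi-compact. So the preimage of $O$ in $Y$ has finite dimensional $H^*_c$, with slopes in $[0,d]$.

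If $O\subseteq\Gr_\kappa$, then $d\le2\langle\kappa,\eta\rangle$. The cohomology sheaves of $\mathcal S_\mu$ on $\Gr_\kappa$ are geometrically constant, with slopes in $[-\langle\mu,\eta\rangle,-\langle\kappa,\eta\rangle]$. Indeed, by \cite[\S\S VI.6-7]{FS} the stalks are those of the intersection complex on the Witt vector Grassmannian, which are pure of Tate type (\cite[\S2]{Zh}). The lemma follows by excision.
\end{proof}

Let $V_\mu$ be the representation of $\widehat G$ of highest weight $\mu$, extended to ${}^LG$. Let $T_\mu$ be its Hecke operator on $D_{\rm lis}({\rm Bun}_\G,\overline\Q_\ell)$. Write $i_b$ for the inclusion of the stratum of $b\in B(\G)$, on which sheaves are complexes of smooth representations of $G_b=\G_b(L)$. We put:
$$\Phi_b:=i_b^*\,T_\mu\, i_{1!}.$$
We need the following results of \cite{FS}. Each sign $\pm$ in them is a matter of convention, independent of $\G$, $\mu$ and $\pi$. We shall not need to know these signs.
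\begin{enumerate}
\item[(F1)] $T_\mu$ carries an action of $W_L$, is adjoint to $T_{\mu^*}$ on both sides, and preserves compact objects and universally locally acyclic (ULA) objects. For irreducible $\pi$, $\mathcal F=i_{1!}\pi$ and $\gamma\in W_L$, the composite $\mathcal F\to T_{\mu^*}T_\mu\mathcal F\xrightarrow{T_{\mu^*}(\gamma)}T_{\mu^*}T_\mu\mathcal F\to\mathcal F$ is the scalar ${\rm tr}(\varphi_\pi(\gamma)|V_\mu)$ (\S\S IX.2, IX.4).
\item[(F2)] If $\tau$ is an irreducible subquotient of the cohomology of $\Phi_b(\pi)$, then $\varphi_\pi$ is obtained from $\varphi_\tau$ through ${}^LG_b\to{}^LG$ and a twist by $(2\eta-2\eta_{\G_b})(q^{\pm\deg/2})$ (\S IX.5, Th.IX.7.2).
\item[(F3)] $\Phi_b=0$ unless $b$ lies in the finite set $B(\G,\pm\mu)$. Then $\nu:=(\pm\nu_b)^\dom\le\mu$, and we also view $\nu$ as a central rational cocharacter of $\G_b$. For $U$ compact open and pro-$p$, $\Phi_b(\ind_U^G1)$ is the colimit of the $R\Gamma_c(Y,\mathcal S_\mu)$ over the quasi-compact open subsets $Y$ of the space of shtukas of level $U$. This space is separated and \'etale over the Schubert variety, and $W_L$ acts through its Weil descent datum (\S IX.3; see also \cite[\S6.4]{HKW}).
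\item[(F4)] Suppose that $\nu=\mu$ and that $\mu$ has an $L$-rational representative $\lambda$. Then $G_b=M_\lambda$, and $i_1^*T_{\mu^*}i_{b!}$ is unnormalized induction from $Q_\lambda:=P_{\pm\lambda}$, up to a shift and a Tate twist. The twist in (F2) is the one which converts it to normalized induction (Cor.IX.7.3 and its proof).
\end{enumerate}

\begin{prop}\label{alternative}
Let $\pi$ be irreducible and $s:=s_\pi$. Suppose that $\langle\mu-\nu,s-\eta\rangle>0$ for every dominant $\nu\in X_*\otimes\Q$ with $\nu<\mu$. Then $\mu$ has an $L$-rational representative $\lambda$, and $r_Q\pi$ has an irreducible subquotient $\tau$ with:
$$\langle\lambda,s_\tau\rangle=\langle\mu,s\rangle.$$
Here $Q$ is one of $P_\lambda$, $P_{-\lambda}$, and does not depend on $\pi$.
\end{prop}
\begin{proof}
{\it Step 1: Two Frobenius actions.} Choose decent representatives for the finitely many $b$ in (F3) (\cite[Def.1.8]{RZ}), and take $L_1$ to contain their fields of definition. The spaces of shtukas, with their period maps, then have models over $L_1$. Let $\gamma\in W_{L_\infty}$ have sufficiently divisible degree $m>0$, and let $z:=(m\nu)(\varpi)$, a central element of $G_b$.

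By the decency equation, the $m$-fold Frobenius pull-back of a modification $\mathcal E_1\dashrightarrow\mathcal E_b$ differs from it by $(m\nu_b)(\varpi)^{\pm1}$. The absolute Frobenius acts trivially on \'etale cohomology. So the Galois action of $\gamma$ defined by the model is $\gamma z^{\epsilon_0}$, where $\gamma$ acts as in (F3) and $\epsilon_0=\pm1$ is a universal sign (compare \cite[3.48-3.49]{RZ}).

By Lemma \ref{slopes}, $\gamma z^{\epsilon_0}$ is locally finite on the cohomology of $\Phi_b(\ind_U^G1)$, and its eigenvalues $\alpha$ satisfy $|v(\alpha)|\le m\langle\mu,\eta\rangle$. The same holds for $\Phi_b(\pi)$, since $\pi$ has a finite resolution by direct summands of finite sums of such compact inductions.

{\it Step 2: Every eigenvalue occurs.} The object $T_\mu i_{1!}\pi$ is compact and ULA, so its endomorphism algebra is finite dimensional. Let $f$ be the minimal polynomial of $\gamma$ in this algebra. By (F1), the trace of $\varphi_\pi(\gamma)^nf(\varphi_\pi(\gamma))$ on $V_\mu$ is zero for all $n$. Hence every eigenvalue of $\varphi_\pi(\gamma)$ on $V_\mu$ is a root of $f$. The corresponding generalized eigenspace is a non-zero direct summand of $T_\mu i_{1!}\pi$, and has a non-zero stalk at some $b$.

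Let $\kappa$ be a weight of $V_\mu$, and apply this to an eigenvalue of valuation $m\langle\kappa,s\rangle$. Let $\tau'$ be an irreducible subquotient of the cohomology of that stalk. By (F2) we have $s_{\tau'}=s'\pm(\eta-\eta_{\G_b})$ with $s'\in Ws$. Step 1 and (\ref{central}) give, for a universal sign $\epsilon$:
\begin{equation}\label{ineq}
\big|\langle\kappa,s\rangle-\epsilon_0\langle\nu,s'\rangle+\epsilon\langle\nu,\eta\rangle\big|\le\langle\mu,\eta\rangle .
\end{equation}
For $\G=\mathbb G_m$ one has $\kappa=\nu=\mu$ and $\eta=0$, while $s=s'$ is arbitrary. Hence $\epsilon_0=1$.

{\it Step 3: The stratum is ordinary.} Suppose first that $\epsilon=1$, and take $\kappa=\mu$. As $\langle\nu,s'\rangle\le\langle\nu,s\rangle$, we get from (\ref{ineq}):
\begin{equation}\label{ineq2}
\langle\mu-\nu,s\rangle\le\langle\mu,s\rangle-\langle\nu,s'\rangle\le\langle\mu-\nu,\eta\rangle .
\end{equation}
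Our hypothesis forces $\nu=\mu$, and then $\langle\mu,s'\rangle=\langle\mu,s\rangle$.

We check that $\mu$ is $L$-rational. At some geometric point, $\mathcal E_b$ is a modification of the trivial bundle bounded by $\mu$ (or $\mu^*$). The part of positive slope of ${\rm ad}\,\mathcal E_b$ has degree $2\langle\mu,\eta\rangle$, and the modification lowers the degree of a subbundle by at most this amount. The corresponding subbundle of ${\rm Lie}(\G)\otimes\mathcal O$ thus has degree $\ge0$. So it equals $\mathfrak u\otimes\mathcal O$ for an $L$-subspace $\mathfrak u$. Geometrically, $\mathfrak u$ is the nilradical of a parabolic subalgebra of type $\pm\mu$, so this parabolic is defined over $L$. Being Galois invariant, $\mu$ gives an $L$-rational central cocharacter $\lambda$ of a Levi factor.

The stratum of $b$ is closed in the open substack defined by $B(\G,\pm\mu)$. Hence the functor in (F4) is right adjoint to $\Phi_b$, and $\Phi_b$ is the unnormalized Jacquet functor of $Q_\lambda$, up to a shift and a Tate twist. So $\tau'$ gives a subquotient $\tau$ of $r_{Q_\lambda}\pi$ with $\langle\lambda,s_\tau\rangle=\langle\mu,s'\rangle$, as required.

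If $\epsilon=-1$, apply (\ref{ineq}) to $\mu^*$ and its weight $\kappa=-\mu$. Let $w_0$ be the longest element of $W$. The lower bound is then (\ref{ineq2}) with $(-w_0\nu,w_0s')$ in place of $(\nu,s')$. We conclude in the same way, taking for $\lambda$ the opposite of a representative of $\mu^*$. Finally, all $L$-rational representatives of $\mu$ are $G$-conjugate, so the choice of $\lambda$ is immaterial.
\end{proof}

\section{Vanishing}

We prove here that the derived completion is zero when $s_\pi\not\le y$.

\begin{prop}\label{induced}
Let $\pi$ be irreducible with $s_\pi\not\le y$. Then $\pi\simeq i_{P_{-\lambda}}\tau$ for an $L$-rational cocharacter $\lambda$ and an irreducible representation $\tau$ of $M_\lambda$ which violate (\ref{emerton}).
\end{prop}
\begin{proof}
Put $s:=s_\pi$. If $s-y$ is not in the span of the roots, then by Galois invariance some central $L$-rational $\lambda$ has $\langle\lambda,s-y\rangle>0$. In this case we take $\tau=\pi$.

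Otherwise, let $\delta$ be the dominant element closest to $s-y$, for a scalar product invariant under $W$ and the Galois group. Let $(\alpha_j)_{j\in J}$ be the simple roots orthogonal to $\delta$. Then:
$$s-y=\delta-\sum_{j\in J}c_j\alpha_j,\qquad c_j\ge0,$$
where $\delta$ is non-zero, Galois invariant and in the span of the roots. Choose a dominant Galois invariant $\mu\in X_*$ with $\langle\mu,\alpha_j\rangle=0$ exactly for $j\in J$. Then $\langle\mu,s-y\rangle=\langle\mu,\delta\rangle>0$. For dominant $\nu\le\mu$ we have:
$$\langle\mu-\nu,s-\eta\rangle=\langle\mu-\nu,\delta\rangle+\langle\mu-\nu,y-\eta\rangle+\sum_{j\in J}c_j\langle\nu,\alpha_j\rangle ,$$
and all three terms are non-negative. If the first is zero, then $\mu-\nu$ is a non-negative combination of the $\alpha_j^\vee$ with $j\in J$. It also pairs non-positively with these $\alpha_j$, hence is zero. So Proposition \ref{alternative} applies to $\mu$ and to every irreducible representation of slope $s$.

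Let $\lambda$ and $Q$ be as in that proposition. Call an irreducible representation $\tau$ of $M_\lambda$ {\it extreme} if $\langle\lambda,s_\tau\rangle=\langle\mu,s\rangle$. By (\ref{central}) this is a condition on $\omega_\tau$, and it contradicts (\ref{emerton}). So $r_Q\pi$ has an extreme irreducible quotient $\tau$, and $\pi\subseteq i_Q\tau$.

We claim that $r_Qi_Q\tau$ has only one extreme constituent. For $i\notin J$ one has $\langle\alpha_i^\vee,s\rangle>0$. Hence, for $x\in Ws$, the function $\langle\,\cdot\,,x\rangle$ attains its maximum $\langle\mu,s\rangle$ at only one point of $W\mu$. By the geometric lemma (\cite[\S6]{Ca}), the trivial double coset contributes $\tau$. Any other constituent $\tau'$ has cuspidal support $w(M_0,\tau_0)$, where $(M_0,\tau_0)$ represents the cuspidal support of $\tau$, $wM_0w^{-1}\subseteq M_\lambda$ and $w\notin M_\lambda$. Since $w^{-1}\lambda\ne\lambda$, we get:
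$$\langle\lambda,s_{\tau'}\rangle=\langle w^{-1}\lambda,s_{\tau_0}\rangle<\langle\lambda,s_{\tau_0}\rangle=\langle\mu,s\rangle,$$
which proves the claim.

Every constituent of $i_Q\tau$ has slope $s$, and so contributes an extreme constituent to $r_Qi_Q\tau$. Thus $i_Q\tau$ is irreducible and equal to $\pi$. It remains to recall that $i_{P_\lambda}\tau$ and $i_{P_{-\lambda}}\tau$ have the same semisimplification.
\end{proof}

\begin{lem}\label{vanish}
Let $\tau$ be an irreducible representation of $M=M_\lambda$ which violates (\ref{emerton}). Then $\LB_i(i_{P_{-\lambda}}\tau)=0$ for all $i$.
\end{lem}
\begin{proof}
Put $t:=\lambda(\varpi)$ and $a:=q^{\langle\lambda^\dom,\eta\rangle}\omega_\tau(t)$, so that $|a|>|\xi(t)|^{-1}$. Let $U$ run over a basis of compact open subgroups with an Iwahori decomposition adapted to $t$. Let $\theta$ be the endomorphism of $\ind_U^G1$ given by $UtU$. Then $\theta^n$ is given by $Ut^nU$, and its norm on $B(\ind_U^G1)$ is at most $\|\rho(t^{-n})\|=O(|\xi(t)|^{-n})$. So $\theta-a$ is invertible there, and all the $\LB_i$ vanish on the cone of $\theta-a$.

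We now use Bernstein's stabilization and second adjointness theorems (\cite{Be}, \cite{Bu}). By these, $\ind_U^G1$ is the direct sum of a representation on which $\theta$ is nilpotent and of $i_{P_{-\lambda}}\ind_{U\cap M}^M1$, on which $\theta$ is induced by $q^{\langle\lambda^\dom,\eta\rangle}t$. Hence all the $\LB_i$ vanish on:
$$i_{P_{-\lambda}}\,{\rm Cone}\big(t-\omega_\tau(t):D\to D\big)$$
for $D=\ind_{U\cap M}^M1$. The same follows for finitely generated projective $D$ and then, by a finite resolution, for $D=\tau$. In the last case the cone is $\tau\oplus\tau[1]$.
\end{proof}

Suppose that (iii) of Theorem \ref{main} fails. By Proposition \ref{induced} and Lemma \ref{vanish}, all the $\LB_i$ vanish on every irreducible subquotient of $\pi$, hence on $\pi$. This proves (i) $\Rightarrow$ (iii).

\section{Galois parameters}

It remains to prove (iii) $\Leftrightarrow$ (iv). We adapt the argument of \cite{FR} and \cite[Prop.6.1]{ST} to ramified parameters.

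Put $\mathcal G:={}^CG$ and $r:=\varphi_\pi^C$. By \cite[Prop.4.1]{BS} and Hilbert 90, a filtered $(\varphi,N)$-module with descent data and coefficients in $\Qpbar$ amounts to a Weil--Deligne representation $V$ with a filtration ${\rm Fil}_\sigma$ for each $\sigma$. This is compatible with tensor products. Up to a positive factor, $t_H-t_N$ becomes:
$$\deg V:=v\big(\det({\rm Frob}|V)\big)+\frac1{[L:\Qp]}\sum_{\sigma,i}i\dim{\rm gr}_\sigma^iV,$$
where Frob has degree $1$. The admissible objects are those which are semistable of degree zero.

Assume (iv). Restrict the homomorphism to $L'$. Its Hodge--Tate cocharacters are then the Galois translates of the $\mu_\sigma$. In each irreducible representation of the identity component $\mathcal G^\circ$, the Newton polygon lies above the Hodge polygon and has the same endpoints. Comparing extreme slopes gives $\langle\kappa,(s_\pi,\frac12)\rangle\le\langle\kappa,(y,\frac12)\rangle$ for every dominant weight $\kappa$ of $\mathcal G^\circ$. This is (iii).

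Assume (iii). Let $H$ be the connected centralizer of $r$, a reductive group. Choose a Borel pair $T_H\subseteq B_H$ of $H$ and a regular unipotent element $u\in B_H$. The rational cocharacters of $T_H$ define only finitely many parabolic subgroups of $\mathcal G^\circ$. For each $\sigma$, choose a $\mathcal G^\circ$-conjugate of $-\mu_\sigma$ whose parabolic subgroup is in generic position with respect to all of them. The filtrations so defined, the Weil group action $w\mapsto r(w)u^{\deg w}$ and the operator $N=0$ give a tensor functor from ${\rm Rep}(\mathcal G)$ to filtered modules.

The Harder--Narasimhan filtrations of its values are compatible with tensor products (\cite{To}). So they are defined by a rational cocharacter $\lambda$ of $\mathcal G^\circ$. By Jordan decomposition they are stable under $r$ and under $u$. As the Zariski closure of the image of $r$ is reductive, we can take $\lambda$ in $H$. The parabolic subgroup of $H$ defined by $\lambda$ contains $u$, hence contains $B_H$. So we can even take $\lambda$ in $T_H$.

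Fix a faithful representation $V$ of $\mathcal G$, and let $(\ ,\ )$ be its trace form on cocharacters. Let $\widetilde s$ be the slope cocharacter of $r$. It commutes with $\lambda$ and is conjugate to $(s_\pi,\frac12)$. The graded piece ${\rm gr}^a_\lambda V$ has slope $a$, so the generic position of the filtrations gives:
$$(\lambda,\lambda)=\sum_aa\deg{\rm gr}_\lambda^aV=(\lambda,\widetilde s)-\frac1{[L:\Qp]}\sum_\sigma(\lambda^\dom,\mu_\sigma).$$
Since $r$ centralizes $\lambda$, the cocharacter $\lambda^\dom$ is Galois invariant, and each $\mu_\sigma$ may be replaced by its average. The right hand side is therefore at most $(\lambda^\dom,(s_\pi-y,0))\le0$. Hence $\lambda=0$, and all values of our functor are admissible.

By \cite{CF}, we obtain a tensor functor from ${\rm Rep}(\mathcal G)$ to potentially crystalline representations. As in \cite[\S6]{BS}, it comes from a continuous homomorphism ${\rm Gal}(\overline L/L)\to\mathcal G(\Qpbar)$. The functor is the tautological one on representations of ${\rm Gal}(L'/L)$, so the homomorphism can be chosen over ${\rm Gal}(L'/L)$. It has the required invariants by construction. This completes the proof of Theorem \ref{main}.\qed

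\end{document}
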